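\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sL}{\mathsf L}
\newcommand{\sN}{\mathsf N}
\newcommand{\sF}{\mathsf F}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sV}{\mathsf V}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\wt}{\widetilde}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Nonlinear Landau damping for the kinetic equation of a Fermi liquid}
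\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Landau's collisionless kinetic equation for a Fermi liquid on a torus. The interaction depends on the momenta, has arbitrary strength, and does not smooth in space. We prove that every analytic homogeneous state satisfying an operator-valued Penrose condition is asymptotically stable under small analytic perturbations. The mean field converges exponentially, and the solution scatters along a new dispersion relation which is determined by the final state. For an isotropic liquid at positive temperature in dimension $d\ge2$, we show that the Penrose condition is equivalent to Pomeranchuk's thermodynamic condition; the main step is to rule out undamped zero sound. Pomeranchuk stability therefore implies nonlinear Landau damping.
\end{abstract}

\maketitle

\section{Introduction}

We consider Landau's collisionless kinetic equation for a Fermi liquid on $\T^d_x\times\R^d_p$, where $\T=\R/2\pi\Z$:
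\begin{equation}\label{FL}
\left\{\begin{aligned}
&\pa_tf+\na_pH\cdot\na_xf-\na_xH\cdot\na_pf=0,\\
&H=E(p)+\cF(h)+\cQ(h),\qquad h=f-\mu .
\end{aligned}\right.
\end{equation}
Here $f(t,x,p)$ is the occupation number of quasiparticles with position $x$ and momentum $p$, and $H(t,x,p)$ is the energy of one quasiparticle. The homogeneous state $\mu(p)$ is a stationary solution, and $E(p)$ is its dispersion relation. Writing $h=\sum_kh_k(p)e^{ik\cdot x}$, the two-body and higher order interactions are
\[
\cF(h)=\sum_{k\in\Z^d}e^{ik\cdot x}\int F_k(p,p')h_k(p')\,dp',\qquad
\cQ(h)=\sum_{n\ge2}\int Q_n(p,p_1,\dots,p_n)\prod_{j=1}^nh(x,p_j)\,dp_j .
\]
For a neutral liquid the interaction is local in space: $F_k=F$, and $F$ is called the Landau function. For a charged liquid $F_k=F+|k|^{-2}$ when $k\neq0$, and \eqref{FL} is the Landau--Silin equation. A typical Landau function is the screened exchange kernel $-(1+|p-p'|^2)^{-1}$.

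The thermal equilibrium at temperature $T>0$ is the Fermi--Dirac state
\begin{equation}\label{FD}
\mu=\frac1{1+e^{(E-E_F)/T}},\qquad \na\mu=-\psi\na E,\qquad \psi:=\frac{\mu(1-\mu)}T .
\end{equation}
If $F_k=F$ is symmetric and $\cQ=0$, then \eqref{FL} formally conserves the free energy
\[
\iint\Big((E-E_F)f+\tfrac12h\cF(h)+Tf\log f+T(1-f)\log(1-f)\Big)dx\,dp ,
\]
and $\mu$ is a critical point. Positivity of the second variation is \emph{Pomeranchuk's condition}:
\begin{equation}\label{Pom}
\int|y|^2\psi\,dp+\iint F(p,p')\,(\psi y)(p')\,\overline{(\psi y)(p)}\,dp\,dp'>0\qquad\forall\,y\in L^2(\psi\,dp)\setminus\{0\}.
\end{equation}
We will show that this static condition governs the long-time nonlinear dynamics near $\mu$.

\subsection{Background and short review of earlier work}
Equation \eqref{FL} was introduced by Landau \cite{Landau} and extended to charged particles by Silin \cite{Silin}. Its linearization predicts a collisionless wave, zero sound, which at $T=0$ is undamped if it travels faster than the particles on the Fermi surface. The stability condition is due to Pomeranchuk \cite{Pom}. We refer to \cite{BP} for the physical theory.

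Nonlinear Landau damping on the torus is well understood when the interaction is a potential $W(x-y)$ at most as singular as Coulomb's. It was proved by Mouhot and Villani \cite{MV}. Simpler proofs, valid for Gevrey index above $\frac13$, were given in \cite{BMM,GNR}, and Ionescu, Pausader, Wang and Widmayer \cite{IPWW} reached the endpoint. The obstacle to lower regularity is the plasma echo \cite{echo}. A contact potential leads to the Vlasov--Benney equation, which loses a derivative; see \cite{JN,HR} for its local theory. In all of these models a particle of momentum $p$ moves with a velocity that is known in advance.

This is no longer so when the interaction depends on the momenta. The spatial mean of the perturbation then changes the velocity $\na_pH$ permanently, so the flow responsible for mixing is itself an unknown. A similar difficulty arises in inviscid damping, where it was overcome by a time-dependent change of coordinates \cite{BM,IJ,MZ}. For Vlasov equations it arises near inhomogeneous states. There Chaturvedi and Luk \cite{CL} and Faou, Rousset and Seetohul \cite{FRS} used modulated action-angle variables to reach long but finite times.

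The closest result for momentum-dependent interactions is that of Nguyen and You \cite{NY}. They prove Landau damping for the Hartree--Fock equation in $\R^d$, $d\ge3$, with a small exchange term; see also \cite{CDSM} for $d\ge4$. In the whole space the perturbation disperses, and the limiting dispersion relation is that of the equilibrium. To our knowledge, nonlinear damping for \eqref{FL} on the torus has been open for momentum-dependent Landau functions, even small ones. We prove it without any smallness assumption on the interaction, and for thermal states we identify exactly when the linear hypothesis holds.

\subsection{Notations}
We write $\jb\zeta=(1+|\zeta|^2)^{1/2}$ and $S_a=\{p\in\C^d:|\Im p|<a\}$. The spaces $\cH_a$ and $\cW_a$ consist of the holomorphic functions on $S_a$ for which, respectively,
\[
\|u\|_a=\sup_{S_a}|u|\qquad\text{or}\qquad |u|_a=\sup_{p\in S_a}\jb{\Re p}^{d+2}|u(p)|
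\]
is finite. A function is called real if it is real at real points. We write $\wt K(z)=\int_0^\infty e^{-zt}K(t)dt$. The constants $C$, and those implied by $\ls$, do not depend on time, frequencies or the perturbation unless stated otherwise. Throughout, for some $a,c_0,C_*>0$:
\begin{itemize}
\item[(A1)] $E$ is real and holomorphic on $S_a$, $D^2E$ is bounded on $S_a$, and $D^2E\ge c_0I$ on $\R^d$.
\item[(A2)] $\mu\in\cW_a$ is real.
\item[(A3)] $F_k$ and $Q_n$ are holomorphic on $S_a^2$ and $S_a^{n+1}$, with $|F_k|\le C_*$ and $|Q_n|\le C_*^n$. At real points $F_{-k}=\overline{F_k}$ and $Q_n\in\R$.
\end{itemize}
Under (A1), the state \eqref{FD} satisfies (A2) after decreasing $a$. Indeed $\Re E$ grows quadratically in $S_a$, and $|\Im E|<\pi T/2$ on the bounded set $\{\Re E\le E_F+T\}$ if $a$ is small.

We call a solution of \eqref{FL} \emph{analytic} if on each compact time interval, for some $r>0$, $h$ is continuous for the norm $\sum_ke^{r|k|}\|h_k\|_{L^1(S_r)}$, each $h_k$ being holomorphic on $S_r$.

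\subsection{Reformulation of the problem}
Set $\Phi=H-E$. We look for a solution whose mean $\Phi_0(t)$ has a limit $\sigma(p)$ as $t\to\infty$, and we put $\phi=\Phi-\sigma$. Then
\[
\pa_th+\Omega_\sigma\cdot\na_xh=\na_x\phi\cdot\na\mu+\na_x\phi\cdot\na_ph-\na_p\phi\cdot\na_xh,\qquad \Omega_\sigma:=\na(E+\sigma).
\]
We take the final velocity $v=\Omega_\sigma(p)$ as a variable. Let
\[
P_\sigma=\Omega_\sigma^{-1},\qquad M_\sigma=D^2(E+\sigma)\circ P_\sigma,\qquad J_\sigma=1/\det M_\sigma,
\]
and define the profile $g$ by
\begin{equation}\label{defg}
h_k(t,p)=e^{-itk\cdot v}g_k(t,v),\qquad v=\Omega_\sigma(p).
\end{equation}
Since $\na_p=M_\sigma\na_v$, we obtain $\pa_tg_k=L_k+N_k$, where
\begin{align}
L_k(t)&=e^{itk\cdot v}\,ik\cdot(\phi_k\na\mu)\circ P_\sigma,\label{defL}\\
N_k(t)&=i\sum_\ell e^{it\ell\cdot v}\Big((\phi_\ell\circ P_\sigma)\,\ell\cdot M_\sigma\big(\na_v-it(k-\ell)\big)g_{k-\ell}-(k-\ell)\cdot(\na\phi_\ell\circ P_\sigma)\,g_{k-\ell}\Big).\label{defN}
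\end{align}
Denote by $\sL^\sigma\Phi$ and $\sN^\sigma(\Phi,g)$ the integrals of $(L_k)$ and $(N_k)$ over $[0,t]$. Denote by $\sF^\sigma g$ and $\sQ^\sigma(g)$ the functions $\cF(h)$ and $\cQ(h)$, with $h$ given by \eqref{defg}. Thus
\begin{equation}\label{defF}
(\sF^\sigma g)_k(t,p)=\int F_k(p,P_\sigma(v))J_\sigma(v)e^{-itk\cdot v}g_k(t,v)\,dv .
\end{equation}
With $h^\sigma_k=h^{in}_k\circ P_\sigma$, the Cauchy problem for \eqref{FL} with datum $\mu+h^{in}$ becomes
\begin{equation}\label{sys}
g=h^\sigma+\sL^\sigma\Phi+\sN^\sigma(\Phi,g),\qquad \Phi=\sF^\sigma g+\sQ^\sigma(g),\qquad \sigma=\lim_{t\to\infty}\Phi_0(t).
\end{equation}
When we estimate these operators, the superscript $\sigma$ is a free parameter entering only through $P_\sigma,M_\sigma,J_\sigma$, and $\phi$ always means $\Phi-\lim\Phi_0$.

The linearization is a Volterra equation: $(\sF^0\sL^0\Phi)_k(t)=\int_0^tK_k(t-s)\Phi_k(s)ds$, where $K_k(t)$ is the operator on $\cH_a$ given by
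\begin{equation}\label{defK}
K_k(t)\varphi=\int F_k(\cdot,p')\,ik\cdot\na\mu(p')\,e^{-itk\cdot\na E(p')}\varphi(p')\,dp' .
\end{equation}
It decays exponentially in $t$ for $k\ne0$ (Proposition \ref{res}). The Penrose condition reads
\begin{equation}\label{Pen}
\sup_{k\ne0}\ \sup_{\Re z\ge0}\big\|(I-\wt K_k(z))^{-1}\big\|_{\cH_a\to\cH_a}<\infty .
\end{equation}

\subsection{Main results}
Our first theorem holds for general homogeneous states.

\begin{thm}\label{T1}
Let $d\ge1$ and assume (A1)--(A3) and \eqref{Pen}. There exist $\eps_0,r>0$ such that, for every real $h^{in}$ with
\[
\eps:=\sup_ke^{a|k|}|h^{in}_k|_a\le\eps_0,
\]
equation \eqref{FL} has a unique global analytic solution with $f(0)=\mu+h^{in}$. Moreover there are real analytic functions $\sigma(p)$ and $h_\infty(x,p)$ with the following properties.
\begin{itemize}
\item[(1)] For all $t\ge0$ and $k\neq0$,
\[
\|H_k(t)\|_a\ls\eps e^{-r|k|\jb t},\qquad \|H_0(t)-E-\sigma\|_a\ls\eps e^{-rt}.
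\]
\item[(2)] For all $t\ge0$,
\[
\|h_\infty\|\ls\eps,\qquad\big\|f\big(t,x+t\na(E+\sigma)(p),p\big)-\mu(p)-h_\infty(x,p)\big\|\ls\eps e^{-rt},
\]
where $\|\cdot\|$ is either the norm of $L^1(\T^d\times\R^d)$ or the supremum over $|\Im x|,|\Im p|<r$.
\item[(3)] If $\bar h_\infty$ is the spatial mean of $h_\infty$, then
\[
\sigma=\cF(\bar h_\infty)+\cQ(\bar h_\infty),\qquad \|\sigma-\cF(h_0^{in})\|_a\ls\eps^2.
\]
\end{itemize}
\end{thm}

The second theorem decides when \eqref{Pen} holds for an isotropic liquid.

\begin{thm}\label{T2}
Let $d\ge2$, $T>0$ and assume (A1)--(A3), with $E$ radial and $\mu$ given by \eqref{FD}. Let $F_k=F+W_k$, where the $W_k$ are nonnegative constants and $F$ is real, symmetric, and satisfies $F(Rp,Rp')=F(p,p')$ for all $R\in O(d)$.
\begin{itemize}
\item[(1)] If Pomeranchuk's condition \eqref{Pom} holds, then \eqref{Pen} holds. Hence $\mu$ is asymptotically stable in the sense of Theorem \ref{T1}.
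\item[(2)] If $W_k\equiv0$ and \eqref{Pom} fails, then \eqref{Pen} fails. If in addition the form in \eqref{Pom} is nondegenerate, there is $c$ with $\Im c>0$ such that, for every $k\ne0$, the linearized equation has a nonzero solution $h_k(p)e^{i(k\cdot x-c|k|t)}$.
\end{itemize}
\end{thm}

\begin{rmk}
The correction $\sigma$ cannot be dropped. By Theorem \ref{T1}(3) it is in general nonconstant and of size $\eps$. Along the unperturbed flow the perturbation behaves like $h_\infty(x-t\na\sigma(p),p)$, which in general has no strong limit.
\end{rmk}

\begin{rmk}
Our constants depend on $T$, and we make no claim at $T=0$. We do not treat collisions, spin, or the unscreened exchange kernel $|p-p'|^{-2}$.
\end{rmk}

\subsection{Heuristic}
This subsection explains the choice of norms and is not used in the proofs. Take $d=1$. Two effects compete with phase mixing.

The first is a drift. A change $\sigma$ of the dispersion relation multiplies the $k$-th mode by $e^{-itk\sigma'(p)}$. In a complex strip this factor can be as large as $e^{c\eps|k|t}$. We therefore need the exact final velocity, and an approximation to any finite order in $\eps$ will not do.

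The second is the echo. If the profile has size $\eps$ and low frequency, the mode $\ell=k+1$ of the field acts on the mode $k$ at time $t$ with strength
\[
\eps\int_0^t\ell k(t-s)e^{-|kt-\ell s|}\,ds\approx\eps t .
\]
Along a chain of echoes $\eta=kt$ is fixed, so the total amplification is at most
\[
\sup_n\prod_{k=1}^n\frac{C\eps\eta}k\le e^{C\eps\eta}.
\]
We should thus work with analytic functions and allow a finite loss in the radius of analyticity.

\subsection{Main idea of the proof}
We solve \eqref{sys} on the whole half-line by one contraction, with $\sigma$ among the unknowns. The interaction is smoothing in $p$. Hence, in the variable $v$, the parameter $\sigma$ appears only in coefficients which are holomorphic on a fixed strip, and the dependence on $\sigma$ costs no derivative. The derivative lost in $N_k$ is recovered from a decreasing radius of analyticity, as in the abstract Cauchy--Kovalevskaya theorem \cite{Nishida}. The same decrease controls the echoes, as in \cite{MV,BMM}.

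Let $\Sigma$ be the set of real $\sigma\in\cH_a$ with $\|\sigma\|_a\le\delta$. The constants $\delta$ and $b$ are fixed in Proposition \ref{coord}. We call a family indexed by $\sigma\in\Sigma$ \emph{regular} if it is bounded and Lipschitz in $\sigma$. Our coefficients do not decay in $v$, so we measure $u\in L^1(\R^d)$ at frequency $\eta$ by duality:
\[
[u]_\eta:=\sup\Big\{\Big|\int u(v)\chi(v)e^{-i\eta\cdot v}dv\Big|:\ \chi\in\cH_b,\ \|\chi\|_b\le1\Big\}.
\]
This is a variant of the modulation space norms \cite{Groch}.

Let $\beta=d+5$ and $\lambda_0=\min\{b/16,\gamma/4\}$, with $\gamma$ from Proposition \ref{res}. For $\zeta=(k,\eta)$ we define
\[
\lambda(t)=\lambda_0\Big(1+\frac1{\sqrt{1+t}}\Big),\qquad A_t(\zeta)=e^{\lambda(t)|\zeta|}\jb\zeta^\beta,\qquad G_t(\zeta)=\frac{\min\{\jb t,\jb\zeta\}}{A_t(\zeta)},
\]
and $D_t(k)=1/A_t(k,tk)$ for $k\ne0$, $D_t(0)=e^{-\lambda_0t}$. The weight $A_t$ decreases in $t$, and
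\begin{equation}\label{mod}
A_t(\zeta')\ls e^{3\lambda_0|\zeta-\zeta'|}A_t(\zeta),\qquad G_t(\zeta')\ls e^{3\lambda_0|\zeta-\zeta'|}G_t(\zeta).
\end{equation}
Let $X$ be the space of families $g_k\in C([0,\infty);L^1(\R^d))$ such that $g_0(t)$ has a limit $g_0(\infty)$ in $L^1$ and
\begin{equation}\label{X}
\|g\|_X:=\sup_{t,k,\eta}\frac{[g_k(t)]_\eta}{G_t(k,\eta)}+\sup_{t,k}\frac{[g_k(t)-\delta_{k0}\,g_0(\infty)]_{tk}}{D_t(k)}<\infty .
\end{equation}
Let $Z$ be the space of families $\Phi_k\in C([0,\infty);\cH_a)$ such that $\Phi_0(t)$ has a limit $\sigma(\Phi)$ and
\[
\|\Phi\|_Z:=\|\sigma(\Phi)\|_a+\sup_{t,k}\frac{\|\phi_k(t)\|_a}{D_t(k)}<\infty,\qquad \phi_k=\Phi_k-\delta_{k0}\,\sigma(\Phi).
\]
In both spaces we require the modes $k$ and $-k$ to be conjugate at real points. All our operators preserve this property. The first term of \eqref{X} allows the profile to grow at high frequency. The second allows no such loss at $\eta=tk$, the frequency which produces the field. Both spaces are complete; for $X$ this follows from Proposition \ref{semi}(3).

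In Section 2 we estimate the mean field, and in Section 3 the profile. Section 4 contains the proof of Theorem \ref{T2}. Its main step is a unique continuation argument in the angular Fourier modes, which excludes undamped zero sound. In Section 5 we prove Theorem \ref{T1}. We end this subsection with two propositions used throughout.

\begin{prop}\label{coord}
There exist $\delta>0$ and $b\in(0,a]$ such that the following holds.
\begin{itemize}
\item[(1)] For $\sigma\in\Sigma$, $\Omega_\sigma$ is a diffeomorphism of $\R^d$, and $P_\sigma$ extends to a holomorphic map $S_b\to S_{a/2}$.
\item[(2)] $M_\sigma$ and $J_\sigma$ are regular in $\cH_b$. The operators $\varphi\mapsto\varphi\circ P_\sigma$ and $\varphi\mapsto\na\varphi\circ P_\sigma$ are regular from $\cH_a$ to $\cH_b$ and from $\cW_a$ to $\cW_b$.
\end{itemize}
\end{prop}

\begin{proof}
By Cauchy's estimates there are $\delta>0$ and $a_1\in(0,a/2)$ such that
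\[
\Re\big(D^2(E+\sigma)(p)w\cdot\bar w\big)\ge\tfrac{c_0}2|w|^2,\qquad p\in S_{a_1},\ w\in\C^d,\ \sigma\in\Sigma .
\]
Since $S_{a_1}$ is convex, $\frac{c_0}2|p-p'|\le|\Omega_\sigma(p)-\Omega_\sigma(p')|\le C|p-p'|$ on $S_{a_1}$. Thus $\Omega_\sigma$ maps $\R^d$ onto $\R^d$ and is biholomorphic on $S_{a_1}$. For real $p$, the image of the complex ball $B(p,a_1)$ contains $B(\Omega_\sigma(p),c_0a_1/2)$. This proves (1) with $b=\min\{a,c_0a_1/2\}$. We also get $\|M_\sigma^{-1}\|\le2/c_0$, that $\jb{\Re P_\sigma(v)}$ is comparable to $\jb{\Re v}$, and that
\[
\tfrac{c_0}2|P_\sigma-P_{\sigma'}|\le|\na(\sigma-\sigma')\circ P_{\sigma'}|\ls\|\sigma-\sigma'\|_a .
\]
Now (2) follows from Cauchy's estimates on $S_{a/2}$.
\end{proof}

\begin{prop}\label{semi}
Let $u\in L^1(\R^d)$.
\begin{itemize}
\item[(1)] We have $[e^{i\xi\cdot v}u]_\eta=[u]_{\eta-\xi}$. If $u\in\cW_b$, then $[u]_\eta\ls|u|_be^{-b|\eta|}$.
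\item[(2)] Suppose that $[u]_\eta\le w(\eta)$ and $w(\eta')\le C_0e^{b|\eta-\eta'|/4}w(\eta)$ for all $\eta,\eta'$. Then
\[
\Big|\int u\chi e^{-i\eta\cdot v}dv\Big|\ls C_0\|\chi\|_{b/2}\,w(\eta)\qquad\forall\chi\in\cH_{b/2}.
\]
\item[(3)] If $[u]_\eta\le e^{-r|\eta|}$ for all $\eta$, with $0<r\le b$, then $u$ extends holomorphically to $S_{r/2}$, and $\|u(\cdot+iy)\|_{L^1\cap L^\infty}\le C_r$ for $|y|<r/2$.
\end{itemize}
\end{prop}

\begin{proof}
The identity in (1) is immediate, and the bound follows by shifting the contour. Choose $\theta\in C_c^\infty(\R^d)$ with $\sum_{n\in\Z^d}\theta(\cdot-n)=1$. Its inverse Fourier transform $\vartheta$ is entire, and $\vartheta(\cdot+iy)$ is bounded in $L^1\cap L^\infty$ for $|y|\le2b$.

For (2), write $\chi=\sum_ne^{in\cdot v}\chi_n$ with $\chi_n=\vartheta*(e^{-in\cdot v}\chi)$. Shifting the contour of the convolution by $-ibn/(3|n|)$ gives $\|\chi_n\|_b\ls e^{-b|n|/3}\|\chi\|_{b/2}$. The integral is bounded by $\sum_n\|\chi_n\|_b[u]_{\eta-n}$, and (2) follows.

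For (3), write $u=\sum_nu_n$, where $u_n=(e^{in\cdot v}\vartheta)*u$ is entire. If $\varphi$ has norm one in $L^1$ or in $L^\infty$, then
\[
\int\varphi(v)u_n(v+iy)dv=e^{-n\cdot y}\int u(v')\chi(v')e^{-in\cdot v'}dv',\qquad\chi(v')=\int\varphi(v)e^{in\cdot v}\vartheta(v+iy-v')dv,
\]
and $\|\chi\|_b\ls1$. Hence $\|u_n(\cdot+iy)\|_{L^1\cap L^\infty}\ls e^{|n||y|}[u]_n$, which is summable.
\end{proof}

\section{Estimates of the mean field}

In this section we invert the linear part of \eqref{sys} and bound the field in terms of the profile.

\subsection{Estimate of the Volterra equation}
We use the resolvent method of \cite{GNR} (see also \cite[Section 2.1]{Luo}), here for an operator-valued kernel.

\begin{prop}\label{res}
For $k\neq0$ we have $\|K_k(t)\|+|k|^{-1}\|K_k'(t)\|\ls|k|e^{-b|k|t}$. If \eqref{Pen} holds, there is $\gamma>0$ such that the solution of $R_k=K_k+K_k*R_k$ satisfies
\[
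\|R_k(t)\|\ls|k|e^{-\gamma|k|t}.
\]
\end{prop}

\begin{proof}
For the first bound, put $p'=P_0(v)$ in \eqref{defK} and shift the contour. The time derivative produces a factor $-ik\cdot v$, which is harmless since $\na\mu\circ P_0\in\cW_b$.

Let $K(t)=|k|^{-1}K_k(t/|k|)$ and $R(t)=|k|^{-1}R_k(t/|k|)$, so that $R=K+K*R$. On $\{\Re z\ge-b/2\}$ the function $\wt K$ is holomorphic and Lipschitz, uniformly in $k$. An integration by parts gives $\|\wt K(z)\|\ls\jb z^{-1}$ there. By \eqref{Pen} and a Neumann series, $(I-\wt K)^{-1}$ is uniformly bounded on $\{\Re z\ge-\gamma\}$ for some $\gamma\in(0,b/2)$. The Laplace transform of $R-K$ is $(I-\wt K)^{-1}\wt K^2$, which is $O(\jb z^{-2})$ on this half-plane. Inverting it on the line $\Re z=-\gamma$ gives $\|R(t)-K(t)\|\ls e^{-\gamma t}$.
\end{proof}

\begin{prop}\label{inv}
If \eqref{Pen} holds, then $I-\sF^0\sL^0$ has a bounded inverse on $Z$.
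\end{prop}

\begin{proof}
The equation $\Phi-\sF^0\sL^0\Phi=\Psi$ has the unique solution $\Phi_0=\Psi_0$, $\Phi_k=\Psi_k+R_k*\Psi_k$. For $k\ne0$ and $s\le t$, \eqref{mod} gives $D_s(k)\ls e^{3\lambda_0|k|(t-s)}D_t(k)$. Since $3\lambda_0<\gamma$, Proposition \ref{res} yields $\|\Phi_k(t)\|_a\ls\|\Psi\|_ZD_t(k)$.
\end{proof}

\subsection{Estimate of the interaction}

\begin{prop}\label{field}
The operators $\sF^\sigma:X\to Z$ form a regular family. If $\|g\|_X,\|g'\|_X\le R$ and $R$ is small, then
\[
\|\sQ^\sigma(g)\|_Z\ls R^2,\qquad\|\sQ^\sigma(g)-\sQ^{\sigma'}(g')\|_Z\ls R\big(\|g-g'\|_X+\|\sigma-\sigma'\|_a\big).
\]
\end{prop}

\begin{proof}
The family $F_k(p,P_\sigma(\cdot))J_\sigma$ is regular in $\cH_b$, uniformly in $k$ and $p\in S_a$. Also $[g_0(\infty)]_0\le\|g\|_X$. So the first claim follows from \eqref{defF} and \eqref{X}.

The $k$-th mode of the term of degree $n$ in $\sQ^\sigma$, as a multilinear map of $g^1,\dots,g^n$, is
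\[
\sum_{k_1+\dots+k_n=k}\int Q_n(p,P_\sigma(v_1),\dots,P_\sigma(v_n))\prod_{j=1}^nJ_\sigma(v_j)e^{-itk_j\cdot v_j}g^j_{k_j}(t,v_j)\,dv_j .
\]
Integrating in one variable at a time, we bound each summand in $\cH_a$ by $C^n\prod_j[g^j_{k_j}(t)]_{tk_j}$. Next we note that
\begin{equation}\label{alg}
\sum_\ell D_t(\ell)D_t(k-\ell)\ls D_t(k).
\end{equation}
For $k=0$ the sum is $O(e^{-2\lambda_0t})$. For $k\neq0$ the terms $\ell=0,k$ are at most $D_t(k)$, and the others are $\ls D_t(k)(\jb\ell^{-\beta}+\jb{k-\ell}^{-\beta})$.

Split each $g^j$ into the constant zero mode $g^j_0(\infty)$ and a remainder, which is controlled by $D_t$. The product of the constant parts gives the limit as $t\to\infty$, and \eqref{alg} bounds the other $2^n-1$ products. Hence the multilinear map has norm at most $C^n$ from $X^n$ to $Z$. By Proposition \ref{coord} its Lipschitz constant in $\sigma$ is at most $nC^n$. It remains to sum over $n\ge2$.
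\end{proof}

\section{Distribution function estimate}

In this section we bound the three terms in the first equation of \eqref{sys}. The parameter $\sigma$ enters each of them only through coefficients which are regular by Proposition \ref{coord}. The estimates below are linear in these coefficients, so the same proofs bound the differences in $\sigma$.

\subsection{Estimate of the data and of the linear term}

\begin{prop}\label{lin}
We have $\|h^\sigma\|_X\ls\eps$ and $\|h^\sigma-h^{\sigma'}\|_X\ls\eps\|\sigma-\sigma'\|_a$. The operators $\sL^\sigma:Z\to X$ form a regular family.
\end{prop}

\begin{proof}
Let $\zeta=(k,\eta)$. By Proposition \ref{semi}(1), $[h_k^\sigma]_\eta\ls\eps e^{-b|\zeta|}\ls\eps/A_t(\zeta)$, and
\begin{equation}\label{Lk}
[L_k(s)]_\eta\ls\|\Phi\|_Z\,|k|D_s(k)e^{-b|\eta-sk|}.
\end{equation}
For $k\ne0$ and $s\le t$, \eqref{mod} gives $A_t(\zeta)D_s(k)\ls e^{b|\eta-sk|/4}$. Therefore
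\[
A_t(\zeta)[(\sL^\sigma\Phi)_k(t)]_\eta\ls\|\Phi\|_Z\int_\R|k|e^{-\frac34b|\eta-sk|}ds\ls\|\Phi\|_Z .
\]
Since $L_0=0$ and $h^\sigma$ is constant in time, these bounds control both terms of \eqref{X}.
\end{proof}

\subsection{Estimate of the nonlinear term}

\begin{prop}\label{bil}
The bilinear maps $\sN^\sigma:Z\times X\to X$ form a regular family. Moreover
\begin{equation}\label{weak}
[L_k(s)]_\eta\ls\|\Phi\|_Z\,e^{-\lambda_0(s+|\zeta|)/4},\qquad[N_k(s)]_\eta\ls\|\Phi\|_Z\|g\|_X\,e^{-\lambda_0(s+|\zeta|)/4},\qquad\zeta=(k,\eta).
\end{equation}
\end{prop}

\begin{proof}
We normalize $\|\Phi\|_Z=\|g\|_X=1$ and write
\[
\zeta_1=(\ell,s\ell),\qquad\zeta_2=\zeta-\zeta_1=(k-\ell,\eta-s\ell),\qquad q=|\ell|\jb{\eta-sk}+|k-\ell| .
\]
Test \eqref{defN} at time $s$ against $\chi e^{-i\eta\cdot v}$, with $\|\chi\|_b\le1$, and put $\chi_\ell=\chi\,(\phi_\ell\circ P_\sigma)M_\sigma\ell$. By Proposition \ref{semi}(3) we may integrate by parts:
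\[
\int e^{-i(\eta-s\ell)\cdot v}\chi_\ell\cdot\big(\na_v-is(k-\ell)\big)g_{k-\ell}\,dv=\int e^{-i(\eta-s\ell)\cdot v}\big(i(\eta-sk)\cdot\chi_\ell-\na\cdot\chi_\ell\big)g_{k-\ell}\,dv .
\]
We have $\|\chi_\ell\|_b+\|\na\cdot\chi_\ell\|_{b/2}\ls|\ell|D_s(\ell)$. The second term of \eqref{defN} contains no derivative of $g$. So Proposition \ref{semi}(2) and \eqref{mod} give
\begin{equation}\label{Nk}
[N_k(s)]_\eta\ls\sum_\ell q\,D_s(\ell)\,G_s(\zeta_2).
\end{equation}
For every $\ell$ we have
\begin{equation}\label{crude}
q\ls\jb\ell\jb s\jb\zeta,\qquad D_s(\ell)\le\jb\ell^{-\beta}e^{-\lambda_0(s+|\zeta_1|)/2},\qquad G_s(\zeta_2)\le e^{-\lambda_0|\zeta_2|}.
\end{equation}
Together with \eqref{Lk} and \eqref{Nk}, this proves \eqref{weak}. By Proposition \ref{semi}(3), $\|N_k(s)\|_{L^1}$ is integrable on $[0,\infty)$. Hence $\sN^\sigma(\Phi,g)$ has the continuity and the limit required in $X$.

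For $s\le t$ we write $A_t(\zeta)=\Gamma A_s(\zeta)$, where $\Gamma=e^{-(\lambda(s)-\lambda(t))|\zeta|}\le1$. Then
\[
A_t(\zeta)\Big[\int_0^tN_k(s)ds\Big]_\eta\ls\sum_\ell\int_0^t\Gamma\,q\,A_s(\zeta)D_s(\ell)G_s(\zeta_2)\big(\mathbf 1_{|\zeta_1|\le|\zeta_2|}+\mathbf 1_{|\zeta_1|>|\zeta_2|}\big)ds=:I_{LH}+I_{HL}.
\]

$\bullet$ \underline{\emph{Estimate of the LH part}.}
Here $A_s(\zeta)\ls e^{\lambda(s)|\zeta_1|}A_s(\zeta_2)$. We also have $A_s(\zeta_2)G_s(\zeta_2)\le\jb s$ and, for every $\ell$ including $\ell=0$,
\[
e^{\lambda(s)|\zeta_1|}D_s(\ell)\ls\jb\ell^{-\beta}\jb s^{-\beta}.
\]
We use the bound for $q$ in \eqref{crude} and sum over $\ell$. Since $\jb s^{2-\beta}\ls|\lambda'(s)|$ and $\pa_s\Gamma=|\lambda'(s)||\zeta|\Gamma$,
\[
I_{LH}\ls\int_0^t\Gamma\jb\zeta\jb s^{2-\beta}ds\ls1+\int_0^t\pa_s\Gamma\,ds\ls1 .
\]

$\bullet$ \underline{\emph{Estimate of the HL part}.}
Here $\ell\ne0$ and $A_s(\zeta)\ls A_s(\zeta_1)e^{\lambda(s)|\zeta_2|}$, so $A_s(\zeta)D_s(\ell)G_s(\zeta_2)\ls\jb{\zeta_2}^{1-\beta}$. The identity $\eta-sk=(\eta-s\ell)-s(k-\ell)$ gives $q\ls|\ell|\jb{\zeta_2}(1+s\mathbf 1_{\ell\ne k})$. Thus
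\[
I_{HL}\ls\sum_{\ell\ne0}\int_0^t|\ell|\jb{\zeta_2}^{2-\beta}\,\Gamma\,(1+s\mathbf 1_{\ell\ne k})\,ds .
\]
We shall use
\begin{equation}\label{schur}
\sum_{\ell\ne0}\int_\R|\ell|\jb{\zeta_2}^{3-\beta}ds\ls\sum_\ell\jb{k-\ell}^{4-\beta}\ls1 .
\end{equation}
Since $s\le t$ and $s\le|\zeta_1|\le|\zeta|+|\zeta_2|$, we have $1+s\ls\jb{\zeta_2}\min\{\jb t,\jb\zeta\}$. Therefore $I_{HL}\ls\min\{\jb t,\jb\zeta\}$, and the first term of \eqref{X} is bounded.

$\bullet$ \underline{\emph{Estimate of the echoes}.}
Let $k\ne0$ and $\eta=tk$. We need $I_{HL}\ls1$. By \eqref{schur} it suffices to show that
\begin{equation}\label{echo}
\Gamma(1+s)\ls\jb{\zeta_2}\qquad\text{for }\ell\ne k .
\end{equation}
This is clear if $s\le2|\zeta_2|$. Otherwise, from
\[
s\le s|k-\ell|\le|tk-s\ell|+|k|(t-s)\le|\zeta_2|+|k|(t-s)
\]
we get $|k|(t-s)\ge s/2$. Since $|\zeta|=|k|\jb t$,
\[
(\lambda(s)-\lambda(t))|\zeta|\ge\frac{\lambda_0(t-s)}{2\sqrt{1+s}\,(1+t)}\,|k|\jb t\ge\frac{\lambda_0s}{6\sqrt{1+s}} .
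\]
Hence $\Gamma(1+s)\ls1$, which proves \eqref{echo}.

$\bullet$ \underline{\emph{Estimate of the zero mode}.}
For $\zeta=0$ we have $q=2|\ell|$, so the term $\ell=0$ is absent from \eqref{Nk}. Thus $[N_0(s)]_0\ls e^{-2\lambda_0s}$ and $[\int_t^\infty N_0\,ds]_0\ls D_t(0)$. Together with the echo estimate, this bounds the second term of \eqref{X}.
\end{proof}

\section{Zero sound and Pomeranchuk's condition}

In this section we prove Theorem \ref{T2}. We use the variable $v=\na E(p)$; this change of variables commutes with rotations. The weight $m=(\psi\circ P_0)J_0$ is positive, radial and has Gaussian decay. For a constant $w\in[0,\sup_kW_k]$ we define
\[
\sV y(v)=\int\big(F(P_0(v),P_0(v'))+w\big)y(v')m(v')\,dv',\qquad B=I+\sV .
\]
The operator $\sV$ is bounded from $L^1(m)$ to $\cH_b$. On $L^2(m)$ it is compact, self-adjoint and real, and it commutes with rotations. Condition \eqref{Pom} says that $B>0$ for $w=0$, and it implies $B>0$ for all $w\ge0$.

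A function $\psi y\,e^{i(k\cdot x-c|k|t)}$, with $k$ along the first axis and $w=W_k$, solves the linearized equation exactly when
\begin{equation}\label{eig}
v_1By=cy .
\end{equation}
Undamped zero sound corresponds to real $c$.

\subsection{Absence of undamped zero sound}

\begin{prop}\label{nozs}
Let $d\ge2$ and let $B$ be injective. If $y\in L^2(m)$ solves \eqref{eig} with $c\in\R$, then $y=0$.
\end{prop}

\begin{proof}
If $c=0$, then $By=0$. Otherwise we may assume $c>0$, by a rotation. Constants in this proof may depend on $y$, $c$ and the rate $\tau$ below. Put $u=By/c\in L^2(m)$ and $\varphi=-\sV y\in\cH_b$. Then
\[
y=v_1u,\qquad(v_1-c)u=\varphi .
\]
Since $u\in L^2_{loc}$, $\varphi$ vanishes on $\{v_1=c\}$. Hence $u$ is real analytic on $\R^d$.

Write $v=(\rho\cos\alpha,\rho\sin\alpha,v'')$ and expand $u=\sum_ju_j(\rho,v'')e^{ij\alpha}$, and likewise $y$ and $\varphi$. We obtain
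\begin{equation}\label{rec}
y_j=\tfrac\rho2(u_{j-1}+u_{j+1}),\qquad y_j-cu_j=\varphi_j,\qquad\varphi_je^{ij\alpha}=-\sV(y_je^{ij\alpha}).
\end{equation}
The sequence $n_j=\int|y_j|\,m\,dv$ is bounded, and $\|\varphi_je^{ij\alpha}\|_b\ls n_j$. We evaluate this function at the complex angle $\alpha=\mp it$, where $e^t=1+b/\rho$. This is allowed because $\rho\sinh t<b$, and it gives
\begin{equation}\label{phij}
|\varphi_j(\rho,v'')|\ls n_j(1+b/\rho)^{-|j|}.
\end{equation}
Keeping $t$ fixed, we see that the $\varphi_j$ extend holomorphically in $\rho$ to a common neighborhood of each $\rho_0>0$, where they are $\ls n_j(1+b/\rho_0)^{-|j|}$.

\underline{\emph{Step 1: A formula for $u_j$}.}
Assume that, for some $\tau\ge0$,
\begin{equation}\label{rate}
n_j\ls e^{-\tau j}\qquad(j\ge0).
\end{equation}
Define $\kappa=\kappa(\rho)\ge0$ by $\cosh\kappa=\max\{c/\rho,1\}$, and let
\[
I_\tau=\{\rho>0:e^{\kappa}<e^\tau(1+b/\rho)\}.
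\]
On $(0,c]$ the function $\rho e^\kappa=c+\sqrt{c^2-\rho^2}$ is decreasing. So $I_\tau$ is an open interval containing $[c,\infty)$. We claim that
\begin{equation}\label{form}
\rho u_j=2\sum_{l>j}U_{l-j-1}(c/\rho)\,\varphi_l\qquad(\rho\in I_\tau,\ j\ge0),
\end{equation}
where $U_n$ is the Chebyshev polynomial of the second kind.

For $\rho>c$, both sides solve the same three-term recurrence, by \eqref{rec}, and both tend to zero as $j\to\infty$. The homogeneous recurrence has characteristic roots of modulus one, so the two sides agree. Next, $|U_n(x)|\le(n+1)|z|^n$ when $2x=z+z^{-1}$ and $|z|\ge1$. By \eqref{rate} and the complex form of \eqref{phij}, the series converges normally in a complex neighborhood of each point of $I_\tau$. Thus \eqref{form} follows by analytic continuation in $\rho$. In particular,
\begin{equation}\label{uj}
\rho|u_j|\ls\sum_{l>j}(l-j)e^{(l-j-1)\kappa}(1+b/\rho)^{-l}n_l\qquad(\rho\in I_\tau,\ j\ge0).
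\end{equation}

\underline{\emph{Step 2: Improving the rate}.}
Define $\delta_0>0$ by $e^{3\delta_0}=1+b/c$. We show that \eqref{rate} implies the same bound with $\tau+\delta_0$ in place of $\tau$. Let $\nu_j=\sup_{l\ge j}n_l$. We consider three cases.

$\bullet$ $\rho\ge c$. For $j\ge1$, \eqref{uj} gives $\rho|u_{j\pm1}|\ls\nu_j\sum_{l\ge j}l(1+b/\rho)^{-l}$. The sum is $O(\jb\rho^2)$ and decreases to zero as $j\to\infty$.

$\bullet$ $\rho<c$ and $\kappa<\tau+\delta_0$. Then $\rho\in I_\tau$ and $1+b/\rho\ge e^{3\delta_0}$. So \eqref{uj} gives $\rho|u_j|\ls e^{-(\tau+3\delta_0)j}$.

$\bullet$ $\rho<c$ and $\kappa\ge\tau+\delta_0$. The Fourier coefficients of $(c-\rho\cos\alpha)^{-1}$ are $e^{-\kappa|j|}/(c\tanh\kappa)$. Since $u=\varphi/(\rho\cos\alpha-c)$, \eqref{phij} gives
\[
|u_j|\ls\sum_{l\in\Z}e^{-\kappa|j-l|}|\varphi_l|\le e^{-(\tau+\delta_0)j}\sum_{l\in\Z}e^{(\tau+\delta_0)l}|\varphi_l|\ls e^{-(\tau+\delta_0)j}.
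\]

We integrate the first identity of \eqref{rec} against $m$. By dominated convergence,
\[
n_j\le Ce^{-(\tau+\delta_0)j}+\epsilon_j\nu_j,\qquad\epsilon_j\downarrow0 .
\]
The right-hand side is nonincreasing in $j$, so it also bounds $\nu_j$. Hence $\nu_j\ls e^{-(\tau+\delta_0)j}$. Starting from $\tau=0$, we conclude that \eqref{rate} holds for every $\tau$.

\underline{\emph{Step 3: Vanishing of all modes}.}
For large $\tau$ we have $I_\tau=(0,\infty)$. Also $e^\kappa\le\Theta(1+b/\rho)$ with $\Theta=\max\{1,2c/b\}$. So \eqref{uj} and \eqref{rec} give, for $j\ge1$,
\[
n_j\le\epsilon_j'\sum_{l\ge j}(l-j+1)\Theta^{l-j}n_l,\qquad\epsilon'_j=C\int(1+b/\rho)^{-j}m\,dv\downarrow0 .
\]
By Step 2, $\nu'_j=\sup_{l\ge j}(2\Theta)^ln_l$ is finite. The last inequality implies $\nu_j'\le4\epsilon_j'\nu_j'$. Thus $n_j=0$ for large $j$, and by \eqref{uj} also $u_j=0$ for large $j$.

Finally, $B(y_je^{ij\alpha})=cu_je^{ij\alpha}$ and $B$ is injective. So $u_j=u_{j+1}=0$ implies $y_j=0$, and then $u_{j-1}=0$ by \eqref{rec}. By downward induction $u=0$.
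\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Write $z=-i|k|c$, so that $\Re z\ge0$ means $\Im c\ge0$. Rotations act isometrically on $\cH_a$. After a rotation, $\wt K_k(z)$ becomes an operator $\mathcal K(w,c)$ depending only on $w=W_k$ and $c$. In the variable $v$,
\[
\mathcal K(w,c)\varphi=-\sV\Big(\frac{v_1}{v_1-c}\,\varphi\Big)\qquad(\Im c>0).
\]
By the first part of Proposition \ref{res}, $\mathcal K$ is Lipschitz in $(w,c)$ up to $\Im c=0$, and its norm is $O(\jb c^{-1})$. It is a compact operator on $\cH_a$. Indeed each $K_k(t)$ is compact, because by Montel's theorem the unit ball of $\cH_a$ is precompact in $L^1(|\na\mu|dp)$.

\underline{\emph{Proof of (1)}.}
By the Fredholm alternative and compactness in $(w,c)$, it suffices to show that $\varphi=\mathcal K(w,c)\varphi$ implies $\varphi=0$.

Suppose $\Im c>0$ and set $y=v_1\varphi/(v_1-c)$. Then $\varphi=-\sV y$, so $y$ solves \eqref{eig}. In $L^2(m)$ we get $\langle v_1By,By\rangle=c\langle y,By\rangle$. The left-hand side is real and $B>0$, so $y=0$ and $\varphi=0$.

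Suppose $c\in\R$. For $\epsilon>0$ set $y_\epsilon=v_1\varphi/(v_1-c-i\epsilon)$. Then
\[
\|\varphi+\sV y_\epsilon\|_{L^\infty}=O(\epsilon),\qquad\|y_\epsilon\|_{L^1(m)}=O(|\log\epsilon|).
\]
Since $\langle y_\epsilon,\sV y_\epsilon\rangle$ is real,
\[
0=\lim_{\epsilon\to0}\Im\langle y_\epsilon,\varphi\rangle=\lim_{\epsilon\to0}\int\frac{\epsilon v_1}{(v_1-c)^2+\epsilon^2}|\varphi|^2m\,dv=\pi c\int_{v_1=c}|\varphi|^2m .
\]
So either $c=0$ or $\varphi$ vanishes on $\{v_1=c\}$. In both cases $y=v_1\varphi/(v_1-c)$ is bounded. As $|y_\epsilon|\le|y|$, dominated convergence gives $\varphi=-\sV y$, and $y$ solves \eqref{eig}. Proposition \ref{nozs} gives $y=0$, and hence $\varphi=0$.

\underline{\emph{Proof of (2)}.}
Here $w=0$. If $By=0$ with $y\ne0$, then $y=-\sV y$ belongs to $\cH_a$ as a function of $p$. It is fixed by $\mathcal K(0,0)=-\sV$, so \eqref{Pen} fails.

Otherwise $B$ is invertible and has $n$ negative eigenvalues, with $1\le n<\infty$. The form $\langle B\cdot,\cdot\rangle$ makes $L^2(m)$ a Pontryagin space of negative index $n$, in which $v_1B$ is self-adjoint on its maximal domain. Pontryagin's theorem \cite{Pont} states that a self-adjoint operator in such a space has an $n$-dimensional nonpositive invariant subspace contained in its domain. Hence \eqref{eig} has a nonzero solution. By Proposition \ref{nozs}, $c\notin\R$, and after conjugation $\Im c>0$. Rotating $y$ gives the growing mode for every $k\neq0$. Moreover $\varphi=-\sV y$ satisfies $(v_1-c)y=v_1\varphi$. So $\varphi$ is a nonzero fixed vector of $\mathcal K(0,c)$, and \eqref{Pen} fails.\qed

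\section{Proof of Theorem \ref{T1}}

We now combine the estimates of Sections 2 and 3.

\begin{proof}[Proof of Theorem \ref{T1}]
The proof has three steps.

\underline{\emph{Step 1: Global stability}.}
By Propositions \ref{inv}, \ref{field} and \ref{lin}, the linear map
\[
\mathcal T(g,\Phi)=(g-\sL^0\Phi,\ \Phi-\sF^0g)
\]
has a bounded inverse on $X\times Z$. System \eqref{sys} reads $\mathcal T(g,\Phi)=\mathcal R(g,\Phi)$, where $\sigma=\sigma(\Phi)$ and
\[
\mathcal R(g,\Phi)=\big(h^\sigma+(\sL^\sigma-\sL^0)\Phi+\sN^\sigma(\Phi,g),\ (\sF^\sigma-\sF^0)g+\sQ^\sigma(g)\big).
\]
The map $\Phi\mapsto\sigma(\Phi)$ is linear, with norm at most one. Consider the ball of small radius $R\le\delta$ in $X\times Z$. By Propositions \ref{field}, \ref{lin} and \ref{bil}, on this ball $\mathcal R$ is bounded by $C(\eps+R^2)$ and has Lipschitz constant at most $C(\eps+R)$. Take $R=C_1\eps$ with $C_1$ large, and then $\eps_0$ small. Then $\mathcal T^{-1}\mathcal R$ is a contraction of the ball, and \eqref{sys} has a solution with
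\begin{equation}\label{bound}
\|g\|_X+\|\Phi\|_Z\ls\eps .
\end{equation}

Define $h$ by \eqref{defg}. The second equation of \eqref{sys} says that $H=E+\Phi$, and the first is then equivalent to \eqref{FL}. By \eqref{weak} and Proposition \ref{semi}(3), $g_k$ and $\pa_tg_k$ are holomorphic on a fixed strip. Their $L^1\cap L^\infty$ norms on this strip decay exponentially in $|k|$. For small $r$, the map $\Omega_\sigma$ sends $S_r$ injectively into $S_{Cr}$ with Jacobian bounded below, and $|e^{-itk\cdot\Omega_\sigma}|\le e^{Crt|k|}$ on $S_r$. Hence $f=\mu+h$ is a classical solution, and it is analytic on every compact time interval.

\underline{\emph{Step 2: Asymptotic behavior}.}
Statement (1) is the bound on $\Phi$ in \eqref{bound}. By \eqref{weak}, each $g_k(t)$ has a limit, and
\[
[g_k(t)-g_k(\infty)]_\eta\ls\eps\,e^{-\lambda_0t/4}e^{-\lambda_0(|k|+|\eta|)/8}.
\]
By \eqref{defg},
\[
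f(t,x+t\Omega_\sigma(p),p)=\mu(p)+\sum_ke^{ik\cdot x}g_k(t,\Omega_\sigma(p)).
\]
So (2) follows from Proposition \ref{semi}(3), with $h_\infty=\sum_ke^{ik\cdot x}g_k(\infty,\Omega_\sigma(p))$ and $r$ small. The proof of Proposition \ref{field} identifies the limit of $\Phi_0(t)$ as $\cF(\bar h_\infty)+\cQ(\bar h_\infty)$. Finally, $L_0=0$ gives $[g_0(\infty)-h_0^\sigma]_0\ls\eps^2$, and (3) follows.

\underline{\emph{Step 3: Uniqueness}.}
Let $f^1$ be the solution above and let $f^2$ be another analytic solution. It suffices to show that if they agree at some time, which we relabel $t=0$, then they agree for small $t>0$. Constants may now depend on both solutions. By \eqref{bound}, $\sum_k\|h_k^1\|_{L^1(\R^d)}\ls\eps$ at all times. So for $r$ and $t$ small, both solutions are analytic with radius $r$ and satisfy
\[
\sum_ke^{r|k|}\|h_k^j(t)\|_{L^1(\R^d)}\le\frac1{2C_*}.
\]
The series defining $\cQ$ then converges, and $w=f^1-f^2$ satisfies
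\[
\sum_ke^{r'|k|}\|H^1_k-H^2_k\|_a\ls\sum_ke^{r'|k|}\|w_k\|_{L^1(\R^d)},\qquad0\le r'\le r .
\]
With $\{f,H\}=\na_pH\cdot\na_xf-\na_xH\cdot\na_pf$, we have
\[
\pa_tw+\na E\cdot\na_xw=-\{w,H^1-E\}-\{f^2,H^1-H^2\}.
\]
Let $\Lambda=\sup_{S_a}\|D^2E\|$. For $t\le1/(2\Lambda)$ and $r/4\le\varrho\le r/2$ put
\[
\|w(t)\|_{(\varrho)}=\sum_ke^{(1-\Lambda t)\varrho|k|}\|w_k(t)\|_{L^1(S_\varrho)} .
\]
On $S_\varrho$ we have $|e^{-i(t-s)k\cdot\na E}|\le e^{\Lambda\varrho|k|(t-s)}$. Duhamel's formula and Cauchy's estimates therefore give
\[
\|w(t)\|_{(\varrho)}\le\frac C{\varrho'-\varrho}\int_0^t\|w(s)\|_{(\varrho')}\,ds,\qquad\frac r4\le\varrho<\varrho'\le\frac r2 .
\]
Iterating $n$ times with steps $r/(4n)$, we get $\|w(t)\|_{(r/4)}\ls(4Cnt/r)^n/n!$. For small $t$ this tends to zero as $n\to\infty$, so $w=0$.
\end{proof}

\end{document}
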